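\documentclass{amsart}
\usepackage{amsthm,amssymb}

\newcommand{\cU}{\mathcal U}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bt}{\beta_1^{(2)}}

\theoremstyle{plain}
\newtheorem*{theorem*}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{coro}[theorem]{Corollary}\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{propo}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Subgroups with finite first $\ell^2$-Betti number and free products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a countable group with positive first $\ell^2$-Betti number, and let $H$ be a subgroup of infinite index whose first $\ell^2$-Betti number is finite. Peterson and Thom proved that $H\cap gHg^{-1}$ is finite for some $g\in G$. We show that, modulo a finite normal subgroup, $g$ can be chosen to satisfy no relation of a prescribed length with coefficients in $H$, or even in a finite product of such subgroups. For torsion groups the bound on the length cannot be dropped. If $H$ is finitely generated, and $G$ is finitely presented or satisfies a weak form of the Atiyah Conjecture, we drop it and obtain $\langle H,g\rangle=H\ast\Z$.
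\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a countable discrete group. We call a subgroup $H\subset G$ \emph{small} if $[G:H]=\infty$ and $\bt(H)<\infty$. For example, finitely generated subgroups of infinite index are small. Given a subset $Y\subset G$ containing $1$, a \emph{reduced $Y$-word of length $m\geq 1$} in an element $g$ is an expression
$$y_0\,g^{\varepsilon_1}\,y_1\cdots g^{\varepsilon_m}\,y_m,\qquad y_i\in Y,\quad \varepsilon_i=\pm1,$$
with $y_i\neq 1$ whenever $0<i<m$ and $\varepsilon_i=-\varepsilon_{i+1}$. We say that $g$ is \emph{$n$-free from $Y$} if no such word of length at most $n$ is trivial in $G$, and \emph{free from $Y$} if this holds for all $n$. An element $g$ is free from a subgroup $H$ exactly when the natural map $H\ast\Z\to\langle H,g\rangle$ is an isomorphism.

The main theorem of J.\ Peterson and A.\ Thom on subgroups \cite[Theorem 5.12]{PT} extends a result of D.\ Gaboriau on normal subgroups \cite[Th\'eor\`eme 6.8]{Ga}. It says that if $\bt(G)>0$, then no infinite small subgroup is $ws$-normal. The essential case is the assertion that $H\cap gHg^{-1}$ is finite for some $g$. This is a statement about relations of length two. Our first result treats relations of any given length, for any number of small subgroups at once.

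\begin{theorem*} (see Theorem \ref{main1})
Let $G$ be a countable group with $\bt(G)>0$ and without non-trivial finite normal subgroups. Let $Y\ni 1$ be a product of finitely many small subgroups and finite sets. For every $n$, some element of $G$ is $n$-free from $Y$. If $G$ is finitely generated, the position of the lazy simple random walk at time $T$ is such an element with probability tending to one.
\end{theorem*}

The condition on finite normal subgroups is only a normalization, see Lemma \ref{radical}. In this generality one cannot take $n=\infty$, because D.\ Osin constructed torsion groups with positive first $\ell^2$-Betti number \cite{O1}.

Already $n=1$ and $n=2$ give more than was known. A group with positive first $\ell^2$-Betti number is not boundedly generated by small subgroups. If it has no non-trivial finite normal subgroups, then any two small subgroups have conjugates which intersect trivially, and no small subgroup is confined.

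\vspace{0.2cm}

Our second result produces actual free products. It involves the condition used in \cite[Section 4]{PT}:
$$(\star)\qquad \mbox{each non-zero element of $\Z G$ acts injectively on $\ell^2G$.}$$
This condition forces $G$ to be torsionfree. It holds for orderable groups and, by recent work of Bunina, Miasnikov and Muliarchyk \cite{BMM}, for torsionfree subgroups of hyperbolic groups.

\begin{theorem*} (see Theorem \ref{main2})
Let $G$ be a countable group with $\bt(G)>0$. Assume that $G$ satisfies $(\star)$, or that $G$ is finitely presented and has no non-trivial finite normal subgroup. Then every finitely generated subgroup $H$ of infinite index admits an element $g$ with $\langle H,g\rangle=H\ast\Z$. One element $g$ serves for finitely many such subgroups.
\end{theorem*}

Under $(\star)$, this conclusion is obtained in \cite[Lemma 4.3]{PT} when the restriction map from $G$ to $H$ in first cohomology has a kernel. That hypothesis fails for all $wq$-normal subgroups, and we do not need it. We do not know whether the theorem holds for every torsionfree group, or for small subgroups which are not finitely generated.

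\vspace{0.2cm}

Earlier extensions of \cite[Theorem 5.12]{PT} keep a normality assumption. P.\ S\'anchez-Peralta \cite{SP} treats higher degrees and subgroups containing a subnormal subgroup of depth two; see also \cite{BFS}. Conclusions closer to ours are known under geometric or separability assumptions. G.\ Arzhantseva \cite{Ar} found free products $H\ast\Z$ for quasiconvex subgroups of torsionfree hyperbolic groups, and Abbott and Dahmani \cite{AD} did so for elliptic subgroups of acylindrically hyperbolic groups. Osin \cite{O2} proved acylindrical hyperbolicity for finitely presented groups with $\bt>0$ which surject onto $\Z$. Products of subgroups of infinite index were studied by A.\ Minasyan \cite{Mi} for quasiconvex subgroups of hyperbolic groups, and by M.\ Shusterman \cite{Sh} for LERF groups of positive rank gradient.

We borrow several ideas. The Bernoulli shift on $G/H$ comes from \cite[Section 6]{PT}. Concentration of the norm of a harmonic cocycle along a random walk goes back to Erschler and Ozawa \cite{EO}, and Lemma \ref{overlap} is a form of the familiar small cancellation property of random words. Our treatment of cuts follows Dunwoody's tracks \cite{Du} and Tim\'ar's argument on minimal cutsets \cite{Ti}.

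\vspace{0.2cm}

The plan of the article is the following. In Section \ref{coh} we construct a cocycle which is bounded along a random set of cosets of the given subgroups. Section \ref{walks} shows that its value at a random element is almost orthogonal to all of its other translates. The two theorems are proved in Sections \ref{bounded} and \ref{free}, and Section \ref{appl} contains applications.

\section{$\ell^2$-cohomology and Bernoulli shifts} \label{coh}

\subsection{Standard facts}

We use the following properties of $\ell^2$-Betti numbers, see \cite{Lu,CG}. If $H\subset G$ has finite index, then $\bt(H)=[G:H]\,\bt(G)$. If $K\subset G$ is finite and normal, then $\bt(G/K)=|K|\,\bt(G)$. If $G$ is an increasing union of subgroups $G_i$, then $\bt(G)\leq\liminf\bt(G_i)$. If $G$ has an infinite amenable normal subgroup, then $\bt(G)=0$. In particular, groups with $\bt(G)>0$ are non-amenable.

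\begin{lemma} \label{radical}
If $\bt(G)>0$, then $G$ has a largest finite normal subgroup $K(G)$. The group $G/K(G)$ has positive first $\ell^2$-Betti number, its non-trivial conjugacy classes are infinite, and small subgroups of $G$ have small images in it.
\end{lemma}
\begin{proof}
The elements with finite conjugacy class form an amenable normal subgroup $K(G)$, which must be finite. It contains every finite normal subgroup. An element whose class is finite modulo $K(G)$ has a finite class in $G$. The other claims follow from the formula for finite normal subgroups.
\end{proof}

Let $(M,\tau)$ be a finite von Neumann algebra and let $\cU$ be its ring of affiliated operators. L\"uck's dimension function is additive on short exact sequences. For a von Neumann subalgebra $N\subset M$ with the restricted trace, the functor $\cU\otimes_N-$ is exact and preserves dimension \cite{Lu,Sa}. The ring $\cU$ is self-injective \cite{Be}, and $\hom_{\cU}(-,\cU)$ preserves dimension \cite[Corollary 3.4]{Th}.

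We apply this to $M=L^\infty(\Omega)\rtimes G$, where $G$ acts on a probability space $(\Omega,\nu)$ and preserves the measure. We identify $L^2(M)$ with $L^2(\Omega;\ell^2G)$. Left multiplication by $g\in G$ is then given by
$$(\pi(g)\xi)(\omega)=\lambda(g)\,\xi(g^{-1}\omega),$$
and $\pi$ is a multiple of the regular representation $\lambda$.

\begin{lemma} \label{dim}
Let $H\subset G$ be a subgroup and let $p\in L^\infty(\Omega)$ be a non-zero $H$-invariant projection. Then $H^1(H;p\,\cU)=\hom_{\cU}(H_1(H;\cU p),\cU)$, and this right $\cU$-module has dimension $\tau(p)\bt(H)$.
\end{lemma}
\begin{proof}
The first claim follows from self-injectivity. Let $N$ be the von Neumann algebra generated by $H$ and $p$. Since $p$ commutes with $H$ and $\tau(xp)=\tau(x)\tau(p)$ for $x\in LH$, the summand $Np$ is a copy of $LH$ of weight $\tau(p)$. Thus $\dim_N H_1(H;Np)=\tau(p)\bt(H)$. Now apply $\cU\otimes_N-$ and dualize.
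\end{proof}

\subsection{A cocycle which is bounded on many cosets}

Let $H_1,\dots,H_k$ be small subgroups of $G$, where $\bt(G)>0$. Fix $\theta\in(0,1)$ with
$$\theta\sum_{j}\bt(H_j)<\bt(G).$$
Let $\Omega=\prod_j\{0,1\}^{G/H_j}$, with the product measure $\nu$ under which each coordinate is $1$ with probability $\theta$. The shift action is ergodic, because every $G/H_j$ is infinite. Let $p_j$ be the indicator function of the event that the coordinate at the coset $H_j\in G/H_j$ is $1$. It is an $H_j$-invariant projection of trace $\theta$.

A probability measure $\mu$ on $G$ will be called \emph{admissible} if it is symmetric and its support contains $1$ and generates $G$. By Kesten's theorem \cite{Ke}, $\|\lambda(\mu)\|<1$ for such a measure on a non-amenable group.

\begin{propo} \label{cocycle}
There are an admissible measure $\mu$ and a cocycle $b\colon G\to L^2(\Omega;\ell^2G)$ for $\pi$, such that
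\begin{enumerate}
\item[(i)] $\sum_s\mu(s)b(s)=0$, and $\sigma^2=\sum_s\mu(s)\|b(s)\|^2$ is positive and finite;
\item[(ii)] $\sup_{h\in H_j}\|p_jb(h)\|<\infty$, for every $j$.
\end{enumerate}
If $G$ is finitely generated, $\mu$ can be any admissible measure of finite support.
\end{propo}
\begin{proof}
By Lemma \ref{dim} and the choice of $\theta$, the $\cU$-linear map
$$H^1(G;\cU)\to\bigoplus_jH^1(H_j;p_j\,\cU),\qquad c\mapsto(p_j\,c|_{H_j})_j,$$
is not injective. So there are a non-inner cocycle $c\colon G\to\cU$ and elements $\xi_j\in\cU$ with $p_jc(h)=(h-1)\xi_j$ for $h\in H_j$.

There are only countably many operators $c(g)$ and $\xi_j$. Intersecting spectral projections, we find projections $q_i\uparrow1$ such that all $c(g)q_i$ and $\xi_jq_i$ lie in $M$. The class of $c$ is a non-zero homomorphism with values in $\cU$, so the class of $cq_i$ is non-zero for some $i$. Replacing $c$ by $cq_i$, we may assume that $c$ takes values in $L^2(M)$ and satisfies (ii).

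Choose an admissible $\mu$ with $\sum_s\mu(s)\|c(s)\|^2<\infty$, and put
$$\eta=(1-\pi(\mu))^{-1}\sum_s\mu(s)c(s),\qquad b(g)=c(g)+(\pi(g)-1)\eta.$$
Then $b$ has mean zero and still satisfies (ii). Since $c$ is not inner, $b$ is non-zero, and hence it does not vanish on the support of $\mu$.
\end{proof}

\section{Random walks} \label{walks}

In this section $G$ is a non-amenable group whose non-trivial conjugacy classes are infinite, and $\mu$ is admissible. We write $X_t=s_1\cdots s_t$, where the $s_i$ are independent with law $\mu$, and $\rho=\|\lambda(\mu)\|<1$. Then $\PP(X_t=x)\leq\rho^t$ for all $x$. Moreover,
\begin{equation} \label{conj}
\lim_{t\to\infty}\PP(X_t^{-1}xX_t=x')=0\qquad\mbox{for } x\neq1 \mbox{ and } x'\in G.
\end{equation}
Indeed, the Markov operator on $\ell^2$ of the conjugacy class of $x$ is a self-adjoint contraction. It has no eigenvalue $1$, as the class is infinite, and no eigenvalue $-1$, as $\mu(1)>0$.

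Let $N_T$ be the largest number of visits to a single element at the times $0\leq t<T$. The walk is transient, so its return probability $q$ is less than one and $\PP(N_T>m)\leq Tq^m$. Hence $\EE N_T^2=O(\log^2T)$.

\subsection{Overlaps of a path with its translates}

\begin{lemma} \label{overlap}
Let $A\subset G$ be finite. For $h\in G$, let $O_T(h)$ be the number of pairs $(t,t')$ with $0\leq t,t'<T$ and $X_t^{-1}hX_{t'}\in A$. Then
$$\EE\sup_{h\neq1}O_T(h)=o(T).$$
\end{lemma}
\begin{proof}
Call a quadruple $(t,t',u,u')$ of times \emph{bad} if there are $a,a'\in A$ with
$$X_t\,a\,X_{t'}^{-1}=X_u\,a'\,X_{u'}^{-1}\neq1.$$
Any two pairs counted by $O_T(h)$, for $h\neq1$, form a bad quadruple. Let $t_1\leq t_2\leq t_3\leq t_4$ be the four times in increasing order, and set $D=(t_2-t_1)+(t_4-t_3)$. We fix $l$ and distinguish three types of quadruples.

\emph{Type 1: $D>l$.} Rewrite the equation as $aX_{t'}^{-1}X_{u'}=X_t^{-1}X_ua'$. The block of increments between $t_1$ and $t_2$ occurs exactly once in it, and so does the block between $t_3$ and $t_4$. Conditioning on everything except the longer block, we see that the quadruple is bad with probability at most $|A|^2\rho^{D/2}$. The expected number of bad quadruples of this type is therefore at most $\epsilon_lT^2$, where
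$$\epsilon_l=24|A|^2\sum_{D>l}(D+1)\rho^{D/2}.$$

\emph{Type 2: $D\leq l$, and $(t_1,t_2)$ is a reordering of $(t,t')$ or of $(u,u')$.} By symmetry, consider the first case. Put
$$x=X_{t_2}^{-1}(X_taX_{t'}^{-1})X_{t_2},\qquad x'=X_{t_3}^{-1}(X_ua'X_{u'}^{-1})X_{t_3},\qquad Z=X_{t_2}^{-1}X_{t_3}.$$
The condition reads $x\neq1$ and $Z^{-1}xZ=x'$. The pair $(x,x')$ is independent of $Z$, and its law depends only on $a$, $a'$, $t-t'$ and $u-u'$. For fixed $l$, only finitely many laws occur. By \eqref{conj} and dominated convergence, the probability of being bad tends to zero as $t_3-t_2\to\infty$. So the expected number of bad quadruples of this type is $o(T^2)$.

\emph{Type 3: all others.} Here $u$ is within distance $l$ of $t$ or of $t'$. Given $h$ and $(t,t')$, at most $2(2l+1)|A|N_T$ of the pairs $(u,u')$ counted by $O_T(h)$ have this property.

Let $Q_T$ be the number of bad quadruples of the first two types. For every $h\neq1$ we obtain
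$$O_T(h)^2\leq Q_T+2(2l+1)|A|N_T\,O_T(h),$$
and thus $O_T(h)\leq Q_T^{1/2}+2(2l+1)|A|N_T$. It follows that the upper limit of $T^{-1}\EE\sup_{h\neq1}O_T(h)$ is at most $\epsilon_l^{1/2}$. Finally, let $l\to\infty$.
\end{proof}

\subsection{Harmonic cocycles}

\begin{propo} \label{orth}
Let $G$ act ergodically on $(\Omega,\nu)$, and let $b$ be a cocycle for $\pi$ satisfying Proposition \ref{cocycle}(i). For every $\delta>0$, with probability tending to one, the vector $\xi=b(X_T)$ satisfies
\begin{align}
\int_\Omega\Big|\,\|\xi(\omega)\|^2-\sigma^2T\,\Big|\,d\nu(\omega)&\leq\delta T, \label{norm}\\
\sup_{h\neq1}\int_\Omega\big|\langle\xi(\omega),(\pi(h)\xi)(\omega)\rangle\big|\,d\nu(\omega)&\leq\delta T. \label{corr}
\end{align}
\end{propo}
\begin{proof}
For a function $v\in L^2(G,\mu;L^2(\Omega;\ell^2G))$ of $\mu$-mean zero, put
$$\xi_t=\pi(X_t)v(s_{t+1}),\qquad S_T(v)=\sum_{t<T}\xi_t.$$
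The $\xi_t$ are martingale differences, so $\EE\|S_T(v)\|^2=T\|v\|^2$. The cocycle identity gives $b(X_T)=S_T(b)$. We show, for every such $v$, that the left sides of \eqref{norm} and \eqref{corr} have expectation $o(T)$, where $\xi=S_T(v)$ and $\sigma=\|v\|$.

By the Cauchy--Schwarz inequality, replacing $v$ by $v'$ changes these expectations by at most $2T\|v-v'\|(\|v\|+\|v'\|)$. It is thus enough to consider a dense set of functions $v$. Truncating and then subtracting the mean, we may assume that all vectors $v(s)(\omega)$ have norm at most $C$ and are supported in one finite set $A_0$. Then $\xi_t(\omega)$ is supported in $X_tA_0$. Set $A=A_0A_0^{-1}$.

The integrand in \eqref{corr} is at most $C^2O_T(h)$, so Lemma \ref{overlap} applies. For \eqref{norm}, write
$$\|S_T(v)(\omega)\|^2=\sum_{t<T}\|v(s_{t+1})(X_t^{-1}\omega)\|^2+2\,{\rm Re}\sum_{t<T}\langle S_t(v)(\omega),\xi_t(\omega)\rangle.$$
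For fixed $\omega$, the second sum is a martingale with increments bounded by $C^2|A|N_T$. Its second moment is $O(T\log^2T)$. The first sum is a Birkhoff sum for the skew product $((s_i)_i,\omega)\mapsto((s_{i+1})_i,s_1^{-1}\omega)$, which is ergodic by Kakutani's random ergodic theorem \cite{Ka}. Divided by $T$, it converges to $\|v\|^2$ in $L^1$.
\end{proof}

\section{Relations of bounded length} \label{bounded}

\begin{theorem} \label{main1}
Let $G$ be a countable group with $\bt(G)>0$ and $K(G)=\{1\}$. Let $H_1,\dots,H_k$ be small subgroups, let $F\ni1$ be a finite set, and put
$$Y=(F\cup H_1\cup\dots\cup H_k)^r$$
for some $r\geq1$. There is an admissible measure $\mu$ such that, for every $n$,
$$\lim_{T\to\infty}\PP(X_T\mbox{ is $n$-free from }Y)=1.$$
If $G$ is finitely generated, every admissible measure of finite support has this property.
\end{theorem}
\begin{proof}
Take $\theta$, $\mu$, $b$ and $\sigma$ from Proposition \ref{cocycle}. Let $C$ be an upper bound for the numbers $\|b(a)\|$ with $a\in F$ and $\|p_jb(h)\|$ with $h\in H_j$. Set
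$$d=(n+1)r,\qquad\delta=\frac{\sigma^2\theta^d}{2n}.$$
By Lemma \ref{radical} and Proposition \ref{orth}, it suffices to prove the following: if $T$ is large and $\xi=b(g)$ satisfies \eqref{norm} and \eqref{corr}, then $g$ is $n$-free from $Y$.

Suppose it is not, and choose a trivial reduced $Y$-word $y_0g^{\varepsilon_1}y_1\cdots g^{\varepsilon_m}y_m$ of minimal length $m\leq n$. Define
$$g_i=\begin{cases}y_0g^{\varepsilon_1}\cdots y_{i-1}&\mbox{if }\varepsilon_i=1,\\ y_0g^{\varepsilon_1}\cdots y_{i-1}g^{-1}&\mbox{if }\varepsilon_i=-1.\end{cases}$$
These $m$ elements are distinct. To see this, let $i<j$ and put $V=y_ig^{\varepsilon_{i+1}}\cdots y_{j-1}$. If $\varepsilon_i=\varepsilon_j$, then $g_i^{-1}g_j$ equals $gV$ or $Vg^{-1}$, a reduced word of length $j-i<m$. If $\varepsilon_i=-\varepsilon_j$, then $g_i^{-1}g_j$ is conjugate to $V$, which is either $y_i\neq1$ or a reduced word of length less than $m$. In all cases $g_i\neq g_j$, by minimality.

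Write each $y_i$ as a product of $r$ elements of $F\cup H_1\cup\dots\cup H_k$, and call all these elements $a_1,a_2,\dots$. There are at most $d$ of them. The cocycle identity gives
\begin{equation} \label{fox}
\sum_{i=1}^m\varepsilon_i\,\pi(g_i)\xi=-\sum_l\pi(u_l)\,b(a_l),
\end{equation}
where $u_l$ is the part of the word in front of $a_l$. For each $a_l\notin F$, choose $j(l)$ with $a_l\in H_{j(l)}$. Let $E\subset\Omega$ be the event that the coordinates at all the cosets $u_lH_{j(l)}$ are equal to $1$. Then $\nu(E)\geq\theta^d$, and $1_E\leq u_lp_{j(l)}u_l^{-1}$ for each of these $l$. Consequently, the right side of \eqref{fox} has norm at most $dC$ after multiplication by $1_E$.

On the other hand, \eqref{norm} gives $\|1_E\pi(g_i)\xi\|^2\geq(\sigma^2\theta^d-\delta)T$, and \eqref{corr} gives $|\langle1_E\pi(g_i)\xi,\pi(g_j)\xi\rangle|\leq\delta T$ for $i\neq j$. Therefore
$$d^2C^2\geq\Big\|1_E\sum_{i=1}^m\varepsilon_i\,\pi(g_i)\xi\Big\|^2\geq m(\sigma^2\theta^d-m\delta)T\geq\tfrac12\sigma^2\theta^d\,T.$$
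This is false for large $T$.
\end{proof}

\begin{remark}
None of the restrictions can be omitted. If $H$ has finite index, every $g$ has a power in $H$ with exponent at most $[G:H]$. If $H$ is a non-trivial normal subgroup, no element is $2$-free from $H$. This applies to the commutator subgroup of a free group of rank two, which has infinite first $\ell^2$-Betti number, and to finite normal subgroups. Finally, let $G$ be a torsion group with $\bt(G)>0$, as in \cite{O1}. Then no element of $G/K(G)$ is free from $\{1\}$, so $n$ has to be finite.
\end{remark}

\section{Free products} \label{free}

\begin{theorem} \label{main2}
Let $G$ be a countable group with $\bt(G)>0$. Assume one of the following:
\begin{enumerate}
\item[(a)] $G$ is finitely presented and $K(G)=\{1\}$;
\item[(b)] $G$ satisfies $(\star)$.
\end{enumerate}
Let $H_1,\dots,H_k$ be finitely generated subgroups of infinite index, and let $F$ be a finite set. Then some $g\in G$ is free from $Y=F\cup H_1\cup\dots\cup H_k$. In particular, $\langle H_j,g\rangle=H_j\ast\Z$ for all $j$.
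\end{theorem}

We may assume that $G$ is finitely generated. Indeed, in case (b), exhaust $G$ by finitely generated subgroups $G_i\supset Y$. The numbers $\bt(G_i)$ are eventually bounded away from zero. If $[G_i:H_j]$ were finite for all $i$, then $\bt(G_i)=\bt(H_j)/[G_i:H_j]$ would tend to zero. So a large $G_i$ satisfies all the hypotheses.

The proof, which occupies the rest of this section, uses level sets of functions of finite energy to construct a space on which we can play ping-pong.

\subsection{Random bonds}

Fix a finite generating set $S$ which contains a generating set of each $H_j$. The Cayley graph has edge set $E=G\times S$, with $(x,s)$ leading from $x$ to $xs$. For a function $f$ on $G$, put $df(x,s)=f(xs)-f(x)$. Let $W\subset\ell^2E$ be the closed subspace of square-summable gradients, and let $W_0=d(\ell^2G)$.

Non-amenability gives an inequality $\|f\|_2\leq C\|df\|_2$ on $\ell^2G$. Hence $W_0$ is closed, and $W\ominus W_0\cong H^1(G;\ell^2G)$ has dimension $\bt(G)$, see \cite[Theorem 2.2]{PT}. We also note:
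\begin{equation} \label{limit}
\mbox{if $df\in W$ and $f$ has a finite limit at infinity, then $df\in W_0$.}
\end{equation}
For a real function $f$ with limit zero, this follows by applying the inequality to the finitely supported functions $(|f|-\epsilon)_+$ and letting $\epsilon\to0$.

For $B\subset G$, let $\partial B$ be the set of edges with exactly one endpoint in $B$. We call $B$ a \emph{bond} if $B$ and $G\setminus B$, its two \emph{sides}, are non-empty and connected. By a \emph{random bond} we mean a bond $B$, depending measurably on a point of a probability space, such that
\begin{enumerate}
\item[(i)] the function $q_B(e)=\PP(e\in\partial B)$ lies in $\ell^2E$, and
\item[(ii)] some fixed edge always belongs to $\partial B$.
\end{enumerate}
We put $u_B(z)=\PP(z\in B)$. Then $|du_B|\leq q_B$, so $du_B\in W$. Left translates of random bonds are random bonds.

\begin{lemma} \label{exist}
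For every $j$ there is a random bond $B_j$ such that $u_{B_j}$ is constant on $H_j$ and $du_{B_j}\notin W_0$.
\end{lemma}
\begin{proof}
As a module over $LH_j$, the space $W\ominus W_0$ has dimension $[G:H_j]\,\bt(G)=\infty$. The edges of the connected subgraph spanned by $H_j$ form finitely many $H_j$-orbits, so restriction to these edges has a kernel. We obtain a real function $f$ which is constant on $H_j$ and satisfies $df\in W\setminus W_0$.

Let $t\in\R$ and $P_t=\{f>t\}$. If $P$ is a component of $P_t$, then each component $B$ of $G\setminus P$ is a bond, and $\partial B$ consists of the edges joining $P$ to $B$. As $P$ and $B$ vary, these boundaries partition $\partial P_t$, and $d1_{P_t}=-\sum d1_B$.

Enumerate the edges as $e_1,e_2,\dots$. Let $I_i$ be the set of those $t$ for which $e_i$ is the first edge in the boundary of one of these bonds, and call this bond $B_{i,t}$. All conditions involved are expressed by countably many inequalities between $t$ and values of $f$, so they are Borel in $t$. The set $I_i$ has measure at most $|df(e_i)|$. Put $f_i=\int_{I_i}1_{B_{i,t}}\,dt$. Then
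$$df=-\sum_idf_i,\qquad\sum_i|df_i|=|df|.$$
The first series converges in $\ell^2E$, so $df_i\notin W_0$ for some $i$. Choosing $t$ uniformly in $I_i$ turns $B_{i,t}$ into a random bond $B$ with $q_B\leq|df|/|I_i|$ and $u_B=f_i/|I_i|$. Since $du_B$ vanishes wherever $df$ does, $u_B$ is constant on $H_j$.
\end{proof}

The next lemma is the only place where finite presentability or the full strength of $(\star)$ is used. For a function $\phi$ on $E$ and a closed path $\gamma$, let $\phi(\gamma)$ be the signed sum of $\phi$ along $\gamma$. Let $W_R\subset\ell^2E$ be the space of those $\phi$ with $\phi(\gamma)=0$ for all closed paths of length at most $R$. These spaces decrease to $W$.

In case (a), fix $R\geq2$ such that $G$ has a presentation on $S$ with relators of length at most $R$. In case (b), fix $R\geq2$ such that $\dim_{LG}W_R<\dim_{LG}W+1$. We say that two bonds are \emph{apart} if no closed path of length at most $R$ contains edges from both of their boundaries.

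\begin{lemma} \label{nested}
Let $B$ and $B'$ be independent random bonds. Almost surely, if they are apart, then all edges of $\partial B$ lie on the same side of $B'$.
\end{lemma}
\begin{proof}
Let $\mathcal A$ be the event that $B$ and $B'$ are apart and $\partial B$ has edges on both sides of $B'$. Let $\phi$ be equal to $d1_B$ on the edges with both endpoints in $B'$, and zero elsewhere. If a closed path $\gamma$ avoids $\partial B$ or $\partial B'$, then $\phi(\gamma)=0$. On $\mathcal A$, this applies to all closed paths of length at most $R$.

Both sides of $B$ are connected. Hence, on $\mathcal A$, there is a closed path $\gamma$ which crosses $\partial B$ exactly twice, once on each side of $B'$. It satisfies $\phi(\gamma)=\pm1$. In case (a) this is impossible, and we are done.

In case (b), suppose that $\PP(\mathcal A)>0$. For a fixed closed path $\gamma$, the expected number of $x\in G$ such that $x\gamma$ meets both boundaries is at most
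$$\sum_{e,e'\in\gamma}\sum_{x\in G}q_B(xe)\,q_{B'}(xe')\leq|\gamma|^2\|q_B\|_2\|q_{B'}\|_2<\infty.$$
So $x\mapsto\phi(x\gamma)$ is almost surely an element of $\Z G$. There are countably many closed paths and countably many elements of $\Z G$. We can therefore fix $\gamma$, a non-zero $\alpha\in\Z G$, and an event $\mathcal A'\subset\mathcal A$ of positive probability on which $\phi(x\gamma)=\alpha(x)$ for all $x$.

The average $\bar\phi$ of $\phi$ over $\mathcal A'$ satisfies $|\bar\phi|\leq q_B/\PP(\mathcal A')$, so it lies in $W_R$. Consider the bounded equivariant map
$$W_R\to\ell^2G,\qquad\psi\mapsto(\psi(x\gamma))_{x\in G}.$$
It vanishes on $W$ and sends $\bar\phi$ to $\alpha$. By $(\star)$, the left translates of $\alpha$ span a dense subspace of $\ell^2G$. This gives $\dim_{LG}W_R\geq\dim_{LG}W+1$, contrary to the choice of $R$.
\end{proof}

\begin{lemma} \label{cross}
Let $B$ and $B'$ be random bonds. Then, as $g\to\infty$ in $G$,
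$$\sup_{z\in G}\ |u_B(z)-u_B(g)|\cdot|u_{B'}(g^{-1}z)-u_{B'}(g^{-1})|\longrightarrow0.$$
\end{lemma}
\begin{proof}
Realize $B$ and $B'$ independently. Let $e$ and $e'$ be fixed edges of their boundaries, and let $\gamma$ and $\gamma'$ be paths from $1$ which contain $e$ and $e'$, respectively. Consider the event $\mathcal G$ that $B$ and $gB'$ are apart, $g\gamma'$ avoids $\partial B$, and $\gamma$ avoids $g\partial B'$.

The probability that the first condition fails is bounded by a fixed finite sum of terms $\sum_xq_B(xe_1)q_{B'}(g^{-1}xe_2)$. These are matrix coefficients of the regular representation, and they tend to zero. The other two conditions fail with probability tending to zero, since $q_B$ and $q_{B'}$ vanish at infinity. Thus $\PP(\mathcal G)\to1$.

Let $P$ be the side of $B$ not containing $g$, and let $P'$ be the side of $gB'$ not containing $1$. Almost surely on $\mathcal G$, Lemma \ref{nested} puts all of $g\partial B'$ on the same side of $B$ as the edge $ge'$, that is, outside $P$. Being connected, $P$ then lies in one side of $gB'$. It contains an endpoint of $e$, which is outside $P'$. Hence $P\cap P'=\varnothing$.

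The two factors in the statement are at most $\PP(z\in P)$ and $\PP(z\in P')$. By independence, their product is at most $1-\PP(\mathcal G)$.
\end{proof}

\subsection{A boundary and ping-pong}

Let $\bar G=G\sqcup Z$ be the spectrum of the unital $C^*$-subalgebra of $\ell^\infty G$ generated by $c_0(G)$ and the left translates of the functions $u_{B_j}$. It is a compact metrizable $G$-space, and these translates separate the points of $Z$.

Suppose that $g_n\to a\in Z$ and $g_n^{-1}\to b\in Z$. For any two of the translates $u,u'$, Lemma \ref{cross} and continuity give
$$\sup_{z\in Z}\ |u(g_nz)-u(g_n)|\cdot|u'(z)-u'(g_n^{-1})|\longrightarrow0.$$
Choosing $u'$ to separate a given point from $b$, we conclude:
\begin{equation} \label{conv}
\mbox{if $z_n\to z\neq b$ in $Z$, then $g_nz_n\to a$.}
\end{equation}
In other words, $G$ acts on $Z$ as a convergence group, and its limit set is all of $Z$. In particular, only finitely many elements fix three given distinct points. Once we know that $Z$ is infinite, this shows that the kernel of the action is finite, and hence trivial.

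To see that $Z$ is infinite, let $V$ be the linear span of the translates of $u_{B_1}$. By \eqref{limit}, the image of $dV$ in $W\ominus W_0$ has linear dimension at most $|Z|$. This image is a non-zero invariant subspace of $\ell^2E$, so it is infinite-dimensional.

We use two facts about convergence groups whose limit set $Z$ has more than two points \cite[Section 2]{Tu}. The space $Z$ has no isolated points. For any disjoint non-empty open sets $O_+,O_-\subset Z$, some $g\in G$ satisfies $g(Z\setminus O_-)\subset O_+$.

\begin{lemma} \label{nowhere}
The closed sets $\Lambda_j=\overline{H_j}\cap Z$ are nowhere dense in $Z$. So is the fixed point set of every $y\neq1$.
\end{lemma}
\begin{proof}
The function $u_{B_j}$ is constant on $\Lambda_j$, but by \eqref{limit} it is not constant on $Z$. So there is a point $z\in Z\setminus\Lambda_j$. Given $a\in\Lambda_j$, choose $h_n\in H_j$ with $h_n\to a$ and $h_n^{-1}\to b\in\Lambda_j$. The points $h_nz$ lie outside $\Lambda_j$, and they converge to $a$ by \eqref{conv}. Hence $\Lambda_j$ has empty interior.

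Suppose that $y\neq1$ fixes a neighbourhood of a point $a\in Z$ pointwise. Choose $x_n\to a$ with $x_n^{-1}\to b$. By \eqref{conv}, each point of $Z\setminus\{b\}$ is fixed by $x_n^{-1}yx_n$ for all large $n$. Applying this to three points, we see that these conjugates take only finitely many values. A value which occurs infinitely often fixes $Z\setminus\{b\}$, and hence $Z$. This contradicts the triviality of the kernel.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
By Lemma \ref{nowhere} and Baire's theorem, there is a point $z_0\in Z\setminus\bigcup_j\Lambda_j$ with trivial stabilizer. It has an open neighbourhood $O$ such that
$$yO\cap O=\varnothing\qquad\mbox{for all }y\in Y\setminus\{1\}.$$
Otherwise there would be $y_n\in Y\setminus\{1\}$ and $z_n\to z_0$ with $y_nz_n\to z_0$. The sequence $(y_n)$ has no constant subsequence, since the stabilizer is trivial. Along a subsequence, $y_n$ and $y_n^{-1}$ therefore converge to points of some $\Lambda_j$, which contradicts \eqref{conv}.

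Choose disjoint non-empty open sets $O_+,O_-\subset O$ and a point $z\in O$ outside both. Choose $g$ with $g(Z\setminus O_-)\subset O_+$; then also $g^{-1}(Z\setminus O_+)\subset O_-$. Let $w=y_0g^{\varepsilon_1}y_1\cdots g^{\varepsilon_m}y_m$ be a reduced $Y$-word. Descending induction on $i$ shows that $g^{\varepsilon_i}y_i\cdots g^{\varepsilon_m}y_mz$ lies in $O_{\varepsilon_i}$. Thus $wz\in y_0O_{\varepsilon_1}$. This set does not contain $z$, so $w\neq1$.
\end{proof}

\section{Applications} \label{appl}

In the first three corollaries, $G$ is an arbitrary countable group with $\bt(G)>0$. By Lemma \ref{radical}, we may assume in the proofs that $K(G)$ is trivial.

\subsection{Intersections of conjugates and confined subgroups}

A subgroup is \emph{confined} if some finite subset of $G\setminus\{1\}$ meets all of its conjugates.

\begin{coro} \label{inter}
Let $H,L\subset G$ be small subgroups and let $F$ be a finite set. There is $g\in G$ with
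$$H\cap g(L\cup F)g^{-1}\subset K(G).$$
In particular, if $K(G)=\{1\}$, every confined subgroup of infinite index has infinite first $\ell^2$-Betti number.
\end{coro}
\begin{proof}
Take an element which is $2$-free from $H\cup L\cup F$.
\end{proof}

For $L=H$, this contains the $s$-normal case of \cite[Theorem 5.12]{PT}, to which the $ws$-normal case is reduced there.

\subsection{Bounded generation}

If $G$ is boundedly generated by subgroups $G_1,\dots,G_k$, then $\bt(G)\leq\sum_i\bt(G_i)$ by \cite[Proposition 7.1]{PT}. Whenever this bound is finite, much more is true.

\begin{coro}
The group $G$ is not a product of finitely many small subgroups and finite sets. Hence, if $G$ is boundedly generated by subgroups with finite first $\ell^2$-Betti numbers, one of them has finite index. Moreover, $H\backslash G/L$ is infinite for all small subgroups $H$ and $L$.
\end{coro}
\begin{proof}
An element which is $1$-free from $Y$ does not belong to $Y$.
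\end{proof}

\subsection{Subnormal subgroups}

Longer words give access to subnormal subgroups of any depth; compare the discussion of Hillman's question in \cite{SP}.

\begin{coro}
A subnormal subgroup of $G$ which is contained in a small subgroup $H$ is contained in $K(G)$.
\end{coro}
\begin{proof}
Let $N\subset H$ be subnormal of depth $d$, and suppose that $1\neq y\in N$. Put $w_0=g$ and $w_{i+1}=w_iyw_i^{-1}$. Then $w_d$ is a reduced $H$-word of length $2^d$, and its value lies in $N$ for every $g$. So no element is $2^d$-free from $H$, contradicting Theorem \ref{main1}.
\end{proof}

\subsection{Maximal subgroups}

\begin{coro}
Let $G$ be a countable group with $\bt(G)>0$ which is finitely presented or satisfies $(\star)$. Then every finitely generated maximal subgroup of $G$ has finite index.
\end{coro}
\begin{proof}
A maximal subgroup $H$ of infinite index contains $K(G)$, so we may assume that $K(G)$ is trivial. If $H$ is finitely generated, Theorem \ref{main2} gives proper inclusions $H\subsetneq H\ast\langle g^2\rangle\subsetneq H\ast\langle g\rangle$, which is absurd.
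\end{proof}

\end{document}
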